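\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\fin}{\bar f^{\,\mathrm{in}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\title{Kinetic equation for the adiabatic invariant in multi-frequency systems with repeated captures into resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Averaging theorems for systems with resonances cover times of order $\e^{-1}$ and discard the trajectories captured into a resonance. When the parameters of the system vary periodically, captures recur, and on times of order $\e^{-3/2}$ they cannot be discarded. We describe the motion on this longer time scale for a slowly modulated one-frequency Hamiltonian system under a small periodic or quasi-periodic perturbation. Infinitely many resonances are crossed in every period of the modulation. For almost every finitely smooth Hamiltonian satisfying two explicit conditions, and for $\e\to0$ outside a set of zero density, the action converges in law to a Markov process with drift and jumps. Its generator is expressed through the areas of the separatrix loops of all resonances. This justifies, for such systems, the kinetic equation of nonlinear wave--particle interaction, without assuming that the phases at different crossings are independent.
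\end{abstract}

\tableofcontents

\section{Introduction}

For a perturbation of size $\e$ of an integrable system, the averaging method predicts the evolution of the slow variables over times $\sim\e^{-1}$. For generic two-frequency systems the error is $O(\sqrt\e|\ln\e|)$ outside a set of initial data of measure $O(\sqrt\e)$, see~\cite{N14}. With more frequencies the mean error is $O(\sqrt\e)$ \cite{N76,AKN}. Neishtadt and Okunev~\cite{NO} carried the two-frequency theory through separatrices of the unperturbed system. In these theorems captured trajectories belong to the exceptional set, and scattering on resonances is counted as an error.

If the perturbation is Hamiltonian, the averaged system says only that the action is constant. The actual evolution of the action is then produced by the effects that have been neglected. Suppose that the parameters vary with period $\sim\e^{-1}$. In each period scattering shifts the action by $\sim\sqrt\e$, and with probability $\sim\sqrt\e$ a capture changes it by $\sim1$. Both effects become of order one at times $\sim\e^{-3/2}$. Treating different crossings as independent, Artemyev, Neishtadt, Vasiliev and Mourenas \cite{ANVM1,ANVM2} derived a kinetic equation for the distribution of the action. Equations of this type, also with many waves, are used for electrons in the radiation belts~\cite{V}.

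The closest rigorous result is due to Dolgopyat~\cite{D}. Under explicit non-degeneracy assumptions he obtained a Markov limit with drift and jumps for systems with \emph{one} fast phase, where resonance means that its frequency vanishes. A diffusion limit for a model map was obtained in~\cite{BDZ}. These proofs follow unstable curves through every crossing. With two or more fast phases the resonances are in general dense. In each period the trajectory meets resonances of all strengths, including ones that are too weak to create hyperbolicity and too strong to be neglected in the variational equations. To our knowledge, no limit theorem on the scale $\e^{-3/2}$ was known in this case.

The purpose of this paper is to prove such a theorem for one action and any number of forcing frequencies. All resonances are taken into account, and the process is not stopped at tangencies with resonant curves. It follows that $\e^{-3/2}$ is the lifetime of the adiabatic invariant whenever the drift is not identically zero. We also show that the limit distribution becomes uniform, in time average, on each interval where the drift does not vanish.

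The theorem concerns \emph{almost every} finitely smooth Hamiltonian and a set of $\e$ of density one. Once the Hamiltonian is chosen, only the initial point is random. However, the proof uses the small-scale structure of a typical $C^r$ function, so it says nothing about a prescribed analytic system. In this respect it complements~\cite{D} and does not contain it. The separatrices crossed below are those of the resonances; the unperturbed system has none.

Section~\ref{s:prelim} recalls scattering and capture. The results are stated in Section~\ref{s:results} and the ideas of the proof in Section~\ref{s:scheme}. Section~\ref{s:plan} is a guide to the remaining sections.

\section{Resonances, scattering, capture}\label{s:prelim}

We consider the system
\begin{equation}\label{e:sys}
\begin{gathered}
\dot I=-\p_\varphi H,\qquad \dot\varphi=\p_IH,\qquad \dot\lambda=\Omega,\qquad \tau=\e t,\\
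H=H_0(I,\tau)+\e H_1(I,\varphi,\lambda,\tau)+\e^2H_2(I,\varphi,\lambda,\tau).
\end{gathered}
\end{equation}
Here $\varphi\in\mathbb T=\mathbb R/2\pi\mathbb Z$, $\lambda\in\mathbb T^d$ with $d\ge1$, and $H$ has period $1$ in $\tau$. The case $d=1$ is the two-frequency case. Put $\omega=\p_IH_0$ and $g=\p_I^2H_0$, and assume $g>0$. We write $\delta=\sqrt\e$ and use, besides $t$ and $\tau$, the times $s=\tau/\delta$ and $T=\delta\tau=\e^{3/2}t$.

A number $\nu$ is a \emph{resonance} if $q\nu+k\cdot\Omega=0$ for some integer $q>0$ and $k\in\mathbb Z^d$. Take the least such $q$ and set $\theta=\varphi+k\cdot\lambda/q$. Along a trajectory we lift $\lambda$ to $\mathbb R^d$, so that $\theta$ is defined modulo $2\pi$. Let $c_{q,k}(I,\tau)$ denote the Fourier coefficients of $H_1$, and put
\[
V=V_\nu(I,\theta,\tau)=\sum_{j\ne0}c_{jq,jk}(I,\tau)e^{ijq\theta},\qquad \bar H_1=c_{0,0}.
\]
Then $\p_\varphi H_1=\sum_\nu\p_\theta V_\nu$. The resonant curve $I=R(\tau)=R_\nu(\tau)$ is defined by $\omega(R,\tau)=\nu$. Near it, in the variables $P=(I-R)/\delta$, $\theta$ and the time $s$, the motion is approximated by the \emph{auxiliary system} with Hamiltonian
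\begin{equation}\label{e:K}
K=\tfrac12gP^2+W(\theta,\tau),\qquad W=V(R(\tau),\theta,\tau)+R'(\tau)\theta .
\end{equation}
Here $\tau$ is frozen and $g=g(R(\tau),\tau)$. A crossing is \emph{weak} if $|R'|>\max_\theta|\p_\theta V|$.

The domains filled by closed trajectories of \eqref{e:K} in the $(P,\theta)$-plane are called \emph{wells}. Let $2\pi S_\nu(\tau)$ be the area of the part of the wells lying in $0\le\theta<2\pi$. When there is one well per period $2\pi/q$, let $2\pi A/q$ be the area enclosed by a closed trajectory, so that $0\le A<S$.

The classical description of one crossing is as follows \cite{AKN,ANVM2}. Passing trajectories change their action on average by $-\delta S\operatorname{sign}R'$. A fraction $\delta(S')_+/|R'|$ is captured. A captured point keeps its value of $A$ and follows the resonant curve until the moment
\[
\hat\tau=\min\{\tau'>\tau:\ S(\tau')=S(\tau)\}.
\]

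\section{Statement of results}\label{s:results}

\subsection{Our setting}
The phase space is $M=[0,1]\times\mathbb T^{1+d}$, with points $x=(I,\varphi,\lambda)$. Its normalized Lebesgue measure $m$ is preserved by the flow. We assume the following.
\begin{itemize}
\item $\Omega$ is Diophantine. For $d=1$ this means $\Omega\ne0$.
\item $H_1$ is $C^\infty$, vanishes with all derivatives at $I=0,1$, and has a bounded extension holomorphic in $\varphi$ in a strip. It is fixed throughout.
\item $(H_0,H_2)$ belongs to the Banach space $\mathcal X$ of pairs with $H_0\in C^r$, $H_2\in C^{r'}$, and $H_2$ vanishing to order $r'$ at $I=0,1$.
\end{itemize}
To have $R_\nu$ defined for all $\tau$, we extend $H_1,H_2$ by zero and $H_0$ as a uniformly convex function of $I\in\mathbb R$. Nothing depends on this extension.

A property holds for \emph{almost every} point of $\mathcal X$ if there is a compactly supported probability measure $\mu$ on $\mathcal X$ such that, for every $X\in\mathcal X$, the point $X+Y$ has the property for $\mu$-a.e.\ $Y$. This is prevalence~\cite{HSY}. Our measure $\mu$ is given explicitly in Section~\ref{ss:random}.

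\subsection{Conditions $A$ and $B$}\label{ss:cond}

\noindent\textbf{Condition $A$.} We have $g>0$. For a.e.\ $I\in(0,1)$, the set of $\tau$ such that $\nu=\omega(I,\tau)$ is a resonance with $V_\nu(I,\cdot,\tau)\not\equiv0$ has an accumulation point at which $\p_\tau\omega(I,\tau)\ne0$.

\medskip\noindent\textbf{Condition $B$.} For every resonance, $R'(\tau)\ne0$ for a.e.\ $\tau$ with $0<R(\tau)<1$. For every $\tau$ the function $W(\cdot,\tau)$ is either monotone (not necessarily strictly) or has exactly two critical points modulo $2\pi/q$, both non-degenerate.

\medskip
Thus infinitely many resonances are really crossed, and each has at most one well per period. Suppose that $g>0$ and that $\omega(I,\cdot)$ is a Morse function for every $I$. This is an open condition, satisfied by $H_0=I^2/2+I\sin2\pi\tau$. Fix a smooth function $\kappa(I)$, positive on $(0,1)$ and flat at the ends. Conditions $A$ and $B$ then hold in the following two cases.
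\begin{enumerate}
\item A wave packet: $d\ge2$ and $H_1=\kappa(I)\kappa_1(\tau)\operatorname{Re}(E(\lambda)e^{i\varphi})$, where $\kappa_1\not\equiv0$ and no Fourier coefficient of $E$ vanishes. Every $V_\nu$ is a sinusoid or zero.
\item $d=1$ and $\sum_{j\ge2}j^3|c_{jq,jk}|<\frac12|c_{q,k}|$ for all coprime $q>0$, $k$, all $0<I<1$ and all $\tau$. Then $\p_\theta^2V_\nu$ has exactly two zeros per period.
\end{enumerate}

\subsection{Kinetic equation}

\begin{lemma}\label{l:area}
The functions $S_\nu$ are absolutely continuous, and $\sum_\nu(\max S_\nu+\Var S_\nu)<\infty$, where $\Var$ is the variation over a period.
\end{lemma}

A bounded function $\rho(I,T)$, weakly continuous in $T$, solves the \emph{kinetic equation} if for all smooth $u$
\begin{equation}\label{e:kin}
\frac d{dT}\int_0^1u\rho\,dI=\sum_\nu\int_0^1\rho(R(\tau),T)\Big[(S')_+\big(u(R(\hat\tau))-u(R(\tau))\big)-SR'\,u'(R(\tau))\Big]d\tau
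\end{equation}
in the sense of distributions. Here $R$, $S$ and $\hat\tau$ depend on $\nu$. The corresponding process moves with velocity
\[
v(I)=-\sum_\nu\ \sum_{\tau\bmod1:\ R_\nu(\tau)=I}S_\nu(\tau)\operatorname{sign}R_\nu'(\tau)
\]
and jumps from $R(\tau)$ to $R(\hat\tau)$ at the rate $(S')_+/|R'|$. These rates are in general unbounded.

\begin{lemma}\label{l:uniq}
Under Condition $B$, the function $v$ coincides a.e.\ with an absolutely continuous function. The $L^1$ norm of a bounded solution of \eqref{e:kin} does not increase. In particular, such a solution is determined by its initial value.
\end{lemma}

\subsection{Main results}
A set $\mathcal E\subset(0,1)$ has \emph{density one} if $|\mathcal E\cap(0,\e_0)|/\e_0\to1$ as $\e_0\to0$. Denote by $I_\e(T)$ the action at time $t=\e^{-3/2}T$, as a function of the initial point at $t=0$.

\begin{theorem}\label{t:main}
Let $r\ge30$, and let $r'$ be large enough in terms of $r$ and $\Omega$. For almost every $(H_0,H_2)\in\mathcal X$, Conditions $A$ and $B$ imply the following.

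Equation \eqref{e:kin} has a bounded solution $\mathcal P_T\rho$ for every bounded initial value $\rho$, and $\mathcal P_T$ extends to a Markov semigroup on $L^1[0,1]$ with $\mathcal P_T1=1$. There is a set $\mathcal E$ of density one such that, for every probability density $\rho_0$ on $M$, all $0\le T_1<\dots<T_n$ and all continuous $u_1,\dots,u_n$,
\begin{equation}\label{e:fdd}
\lim_{\mathcal E\ni\e\to0}\int_M\prod_{i=1}^nu_i(I_\e(T_i))\,\rho_0\,dm
=\int_0^1u_n\mathcal P_{T_n-T_{n-1}}\big(\cdots u_2\mathcal P_{T_2-T_1}(u_1\mathcal P_{T_1}\langle\rho_0\rangle)\big)\,dI .
\end{equation}
Here $\langle\rho_0\rangle$ is the average over $\varphi,\lambda$. In other words, the finite-dimensional distributions of $I_\e$ converge to those of the Markov process described by \eqref{e:kin}.
\end{theorem}

\begin{corollary}\label{c:relax}
In Theorem~\ref{t:main}, the averages $T^{-1}\int_0^T\mathcal P_{T'}\rho\,dT'$ converge in $L^1$ as $T\to\infty$. The limit is constant on every interval on which $v\ne0$.
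\end{corollary}

For one resonance, relaxation in the kinetic equation was studied in~\cite{ANV}. As an example, take the wave packet above, with $H_0$ close to $I^2/2+I\sin2\pi\tau$ and $\kappa_1$ compactly supported in $(1/4,3/4)$. All terms of $v$ have the same sign. If the amplitude is large enough, $v<0$ on any prescribed compact subinterval of $(0,1)$. The limit in Corollary~\ref{c:relax} is then constant on this subinterval, whatever the initial distribution.

\section{Scheme of proof}\label{s:scheme}

We transport a bounded density by the flow and average it over many periods. A corrector of the kind used in \cite{Kas,N76} expresses the evolution of the action through the weak limits of this density near the resonances. Equation \eqref{e:kin} follows once we know that the density arriving at a resonance is equidistributed in the phase, even when tested on the arcs of length $\sim\delta$ that lead to capture. Lower bounds suffice, since they also apply to the complementary density. We may therefore discard sets whose measure is small but much larger than $\delta$. For the same reason, escapes and tangencies need no separate analysis.

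Equidistribution is obtained within the single period preceding the crossing. A very small term of $H_2$, which the trajectory has not met before, displaces it by an amount $\sim\e^{C}$ independent of its past. This uncertainty is then amplified by a fixed number of weak crossings. We follow two trajectories and show that each weak crossing reduces the $L^2$ norm of their joint density by a power of $\e$, up to a bounded part. Between these crossings we use only preservation of area, which keeps that norm unchanged. Hence no estimates of derivatives are needed at the infinitely many other resonances.

Several ideas have precedents. Vanishing noise is used to define probabilities of capture in~\cite{BF}, and very small noise is combined with strong stretching in~\cite{BXY}. A frozen random field acts as noise along a trajectory that does not revisit its past in~\cite{KP}. Two-point motion is a standard route to almost sure mixing~\cite{DKK}. The analysis of a single crossing follows the classical lines of \cite{N14,N17,NO}.

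\section{Plan of the rest of the paper}\label{s:plan}

Section~\ref{s:lemmas} contains the lemmas on one period of the motion and a technical theorem on the distribution of phases. Theorem~\ref{t:main} is deduced from them in Section~\ref{s:main}. The lemmas on resonant zones are proved in Section~\ref{s:zones}. Pairs of trajectories are studied in Section~\ref{s:pairs}, and the technical theorem is proved in Section~\ref{s:phases}. The appendices contain the proofs of Lemmas~\ref{l:area}, \ref{l:uniq} and Corollary~\ref{c:relax}.

\section{Approaching resonances and passing through resonances}\label{s:lemmas}

Below, constants do not depend on $\e$ and are uniform for $(H_0,H_2)$ near a given point of $\mathcal X$. They may depend on the resonance, except in Lemma~\ref{l:corr}.

\subsection{The measure $\mu$}\label{ss:random}
Fix a smooth $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$ and support in $(-2,2)$. Let $\mu$ be the law of the pair
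\begin{align*}
h_0&=\sum_{\ell}\sum_{I_c,\tau_c}\ell^{r+1}\chi\Big(\frac{\tau-\tau_c}\ell\Big)\chi(y)\Big(ay+\frac{by^2}2\Big),\qquad y=\frac{I-I_c}\ell,\\
h_2&=\sum_{\eta}\sum_{\lambda_c,\tau_c}\eta^{r'+1}\chi\Big(\frac{\tau-\tau_c}\eta\Big)\chi\Big(\frac{\lambda_1-\lambda_c}{2\pi\eta}\Big)\kappa(I)(\xi_1+\xi_2I+\xi_3\cos\varphi+\xi_4\sin\varphi).
\end{align*}
The scales $\ell,\eta$ run over $2^{-j}$, $j\ge3$. In $h_0$ we take $I_c\in\ell\mathbb Z\cap[0,1]$ and $\tau_c\in\ell\mathbb Z/\mathbb Z$. In $h_2$ we take $\lambda_c/2\pi$ and $\tau_c$ in $\eta\mathbb Z/\mathbb Z$. Each term has its own coefficients $a,b$ or $\xi_i$; all of them are independent and uniform on $[-1,1]$. The terms of one scale have total norm $O(\ell)$ or $O(\eta)$ in $\mathcal X$, so $\mu$ has compact support.

We add $(h_0,h_2)$ to a fixed point of $\mathcal X$ and denote the result by $(H_0,H_2)$. The symbols $\mathsf P,\mathsf E$ refer to the coefficients. From now on $\ell$ and $\eta$ denote the largest scales with
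\[
\ell\le\e^{1/(4r)},\qquad\eta\le\e^3 .
\]

\subsection{Improved adiabatic invariant}
Put $Y(y)=y/(1+y^2)$ and $y_\nu=(\omega-\nu)/\delta$.

\begin{lemma}\label{l:corr}
For smooth $u$, the function $U=u(I)+\delta u'(I)\sum_\nu V_\nu Y(y_\nu)=u+O(\delta)$ satisfies
\[
\frac{dU}{d\tau}=u'(I)\sum_\nu\Psi_\nu+O_{L^1(m)}(\e|\ln\e|),\qquad
\Psi_\nu=-\frac{\p_\theta V_\nu}{1+y_\nu^2}+V_\nu Y'(y_\nu)(\p_\tau\omega-g\,\p_\varphi H_1),
\]
uniformly in $\tau$. Consequently
\begin{equation}\label{e:mean}
\int_M\sup_{\tau_1\le\tau\le\tau_2}|I(\tau)-I(\tau_1)|\,dm\le C\delta(1+\tau_2-\tau_1).
\end{equation}
\end{lemma}
\begin{proof}
Along trajectories,
\[
\frac{dI}{d\tau}=-\sum_\nu\p_\theta V_\nu+O(\e),\quad
\frac{dV_\nu}{d\tau}=\frac{y_\nu}\delta\p_\theta V_\nu+O(\|V_\nu\|_{C^1}),\quad
\delta\frac{dy_\nu}{d\tau}=\p_\tau\omega-g\p_\varphi H_1+O(\e).
\]
This gives the formula with the remainder $O(\e+\delta\sum\|V_\nu\|_{C^1}|Y(y_\nu)|)$. Since $g>0$, we have $\int|Y(y_\nu)|\,dI\le C\delta|\ln\delta|$ and $\int|\Psi_\nu|\,dm\le C\delta\|V_\nu\|_{C^1}$. Finally, $\sum\|V_\nu\|_{C^1}<\infty$. For \eqref{e:mean}, take $u=I$ and use the invariance of $m$.
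\end{proof}

\subsection{Resonant zones}\label{ss:windows}
Fix a resonance. A \emph{branch} is a compact interval of $\tau$ on which $0<R<1$ and $R'\ne0$. On a branch, $\tau_*(\cdot)$ denotes the inverse of $R$. Actions will always be taken in a compact part of the interior of its domain.

\begin{lemma}\label{l:nf}
Consider a region $|I-R(\tau)|\le C\ell$ over a compact interval on which $0<R<1$.

a) After a canonical change of $(I,\varphi)$, $O(\e)$-close to the identity in $C^1$, the equations for $(P,\theta)$ in the time $s$ have, for bounded $P$, a Hamiltonian $K+\delta K_1(P,\theta,\tau)$, up to terms that are $O(\e)$ together with their first derivatives in $P,\theta$.

b) Over a branch, where $n=|I-R|/\delta$ is large, there are canonical variables
\begin{equation}\label{e:phase}
J=I+O(\delta/n),\qquad
\vt=\theta+O(n^{-2})+\frac1\e\int_\tau^{\tau_*(J)}(\omega-\nu+\e\p_I\bar H_1)(J,\tau')\,d\tau'
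\end{equation}
with the following property. Along any piece of trajectory on which $n\ge n_1$, the flow in the variables $(J/\delta,\vt)$ differs from the identity by $O(n_1^{-2})$, and its derivative differs from the identity by $O(n_1^{-1})$.

The change in a) and the $O$-terms in \eqref{e:phase} depend only on $H$ and its derivatives at the current value of $\tau$.
\end{lemma}

Divide the action axis into \emph{cells} $|J-I_c|\le\ell/2$, $I_c\in\ell\mathbb Z$. Given a branch and a cell, the \emph{inner window} $[\tau^-,\tau^+]$ is the smallest interval with ends in $\ell\mathbb Z$ containing the $\ell$-neighborhood of $\tau_*([I_c-\ell,I_c+\ell])$. The \emph{window} is $[\tau^--4\ell,\tau^++4\ell]$. The values of $(J,\vt,\lambda)$ at its left end, with $J$ in the cell and $\lambda$ lifted to $[0,2\pi)^d$, are the \emph{entrance data}. We keep the notation $m$ for the measure in these variables.

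Let $\mathbf a=(a_-,b_-,a_+,b_+)$ be the coefficients of the two terms of $h_0$ with scale $\ell$ and centers $(I_c,\tau^\pm\pm2\ell)$. We call them the \emph{controls} of the window. They affect $H$ only in its two end pieces, and changing them does not move the window. Let $\vt^0$ be the phase \eqref{e:phase} computed for $\mathbf a=0$. For $J$ in the cell, \eqref{e:phase} gives exactly $\vt=\vt^0+\alpha_-(J)$ at the left end of the window and $\vt^0=\vt+\alpha_+(J)$ at the right end, where
\begin{equation}\label{e:alpha}
\alpha_\pm(J)=B\,\frac{\ell a_\pm+b_\pm(J-I_c)}\delta,\qquad B=\frac{\ell^r}\delta\int\chi\ \asymp\ \e^{-1/4}.
\end{equation}

\begin{lemma}[On scattering]\label{l:scat}
Suppose that the crossing at the action $J_0$ is weak and $V\not\equiv0$ there. Put $p=(J-J_0)/\delta$. For bounded $p$, the passage through the window is given in the variables $(p,\vt)$ by a map
\[
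\mathcal K_{\mathbf a}(p,\vt)=(p+\sigma(\vt),\vt)+o(1)\quad\text{in }C^1,\qquad \p_{\mathbf a}\mathcal K_{\mathbf a}=O(1).
\]
The function $\sigma$ is periodic, analytic and non-constant. It depends on $(J_0,H_0)$ continuously in $C^1$, and the estimates are locally uniform in $J_0$.
\end{lemma}

A \emph{test} is a measurable rule assigning to $\e,H,J,\lambda$ a set $\Gamma\subset\mathbb T$ of entrance phases, of normalized length $|\Gamma|\ge\e$, and using only the restriction of $H$ to the inner window of the cell of $J$. We put
\[
\psi(J,\vt,\lambda)=\mathbf 1_\Gamma(\vt)/|\Gamma| .
\]
A fixed arc is an example of a test.

\begin{lemma}[On capture]\label{l:capt}
There is a countable family of tests, independent of $H$, with the following property. Let Condition $B$ hold, and let $S>0$, $S'>0$ on a branch. For every $\beta>0$ the family contains a test such that, for small $\e$,
\[
|\Gamma|\ge(1-3\beta)\,\delta\,(S'/|R'|)(\tau_*(J)).
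\]
A trajectory with entrance phase in $\Gamma$ stays $O(\delta)$-close to the resonant curve from the moment $\tau_*(J)$ until the end of the branch. From a moment $\tau_*(J)+o(1)$ until the end of the branch it lies in a well and has $A=S(\tau_*(J))+o(1)$.
\end{lemma}

\subsection{Distribution of phases}
A \emph{weight} with horizon $T_0$ is a function of the trajectory of the form $w$ or $1-w$, where
\[
w=\rho_0(x(0))\prod_iu_i(I_\e(T_i)),\qquad 0\le T_i\le T_0,
\]
and $\rho_0,u_i$ are continuous with values in $[0,1]$. Let $f(x,\tau)$ be the weight of the trajectory passing through $x$ at the moment $\tau$. Take a smooth $\zeta\ge0$ with compact support in $(T_0,\infty)$ and integral $1$, and set
\[
\bar f(x,\tau)=\delta\sum_{j\in\mathbb Z}\zeta(\delta(\tau+j))f(x,\tau+j).
\]
This function has period $1$ in $\tau$ and satisfies $0\le\bar f\le1+O(\delta)$. Since the system on $M$ is periodic in $\tau$, we have $d\bar f/d\tau=O(\delta)$ along trajectories. Write $\fin(J,\vt,\lambda)$ for the value of $\bar f$ at given entrance data.

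\begin{theorem}\label{t:phases}
Fix a resonance, an interval of $\tau$, a test, a weight and $\zeta$. Almost surely the following holds. If Condition $A$ is satisfied and the interval is a branch, then along a set of $\e$ of density one
\[
Z_\e(\Delta):=\int_{J\in\Delta}\fin\,(\psi-1)\,dm\to0
\]
for every compact interval $\Delta$ in the interior of the domain of $\tau_*$.
\end{theorem}

\section{Proof of the main theorem}\label{s:main}

Apply Theorem~\ref{t:phases} to all resonances, all rational intervals, the tests given by rational arcs and by Lemma~\ref{l:capt}, and countable dense families of $\rho_0,u_i,T_i,\zeta$. Countably many sets of density one contain a common set of density one, each up to a part bounded away from $0$. So almost surely one set $\mathcal E$ serves for all these data. Fix such a Hamiltonian satisfying Conditions $A$ and $B$, a weight, and a sequence $\e\to0$ in $\mathcal E$.

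\subsection{Weak limits}
By \eqref{e:mean}, along a subsequence $\int u(I)f(x,T/\delta)\,dm\to\int u\rho(I,T)\,dI$ for all continuous $u$, locally uniformly in $T$. Here $0\le\rho\le1$ and $\rho$ is weakly continuous. We will show that $\rho$ solves \eqref{e:kin} for $T\ge T_0$. Fix $\zeta$ and put $\bar\rho=\int\zeta\rho\,dT$.

By \eqref{e:mean} and $\delta\ll\ell$, the trajectories that change their cell, or cross an end of $\Delta$, within a bounded interval of $\tau$ have measure $o(1)$. Hence $\int_{J\in\Delta}\fin dm=\int_{I\in\Delta}\bar f(x,0)\,dm+o(1)$, and Theorem~\ref{t:phases} gives
\begin{equation}\label{e:in}
\int_{J\in\Delta}\fin\psi\,dm\to\int_\Delta\bar\rho\,dJ .
\end{equation}

Passing to a further subsequence, assume that for each $\nu$ the functions $\bar f(R(\tau)+\delta P,\varphi,\lambda,\tau)$ converge weakly-$*$ to some $F$. We consider only $\tau$ with $0<R<1$, since $V=0$ for other $\tau$. In these variables the derivative $d/d\tau$ along the flow is the divergence-free field
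\[
\e^{-1}(\nu\p_\varphi+\Omega\cdot\p_\lambda)+\delta^{-1}\big(gP\p_\varphi-(R'+\p_\varphi H_1)\p_P\big)+O(1).
\]
Testing $d\bar f/d\tau=O(\delta)$ against smooth functions shows that $F=F(P,\theta,\tau)$. Testing it against functions of $(P,\theta,\tau)$ then shows that $F$ is invariant under the field $X_K=gP\p_\theta-\p_\theta W\p_P$ of the auxiliary system. So $F=F(A,\tau)$ in the wells.

By Lemma~\ref{l:nf}a and one-frequency averaging \cite[Ch.~6]{AKN}, in a compact part of a well $A$ changes by $O(\delta)$ over bounded intervals of $\tau$, in both directions of time. Since the flow preserves $m$ and almost preserves $\bar f$,
\begin{equation}\label{e:adiab}
\p_\tau F(A,\tau)=0\quad\text{in }\{0<A<S(\tau)\}.
\end{equation}

\subsection{Passing and captured trajectories}
In the next two arguments we bound $F$ from below by counting trajectories according to their entrance data. We drop the values of $J$ that are $\sqrt{\ell\delta}$-close to the ends of the cells; they have measure $o(1)$. No trajectory is then counted twice, since the action changes by $O(\delta)$ between entrance and resonance. Each lower bound is in fact an equality, because it also holds for the complementary weight, with $1-F$ and $1-\bar\rho$ in place of $F$ and $\bar\rho$.

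First we show that
\begin{equation}\label{e:out}
F=\bar\rho(R(\tau))\quad\text{a.e.\ outside the wells.}
\end{equation}
Over the interior of a branch, the points outside the wells at which $K$ is not a critical value of $W$ form an open set. It has full measure in the complement of the wells. Let $e(P,\theta,\tau)\ge0$ be continuous, $2\pi/q$-periodic in $\theta$ and compactly supported in this set. Let $\Xi(J,\vt)$ be the integral $\int e\,ds$ along the unbounded trajectory $K=R'\vt$ of the auxiliary system at $\tau=\tau_*(J)$. This function is continuous. By Lemma~\ref{l:nf} and formula \eqref{e:frozen} below, the integral of $e$ along the true trajectory with entrance data $(J,\vt,\lambda)$ is at least $\Xi-o(1)$. Using \eqref{e:in} for fixed arcs, we get
\[
\frac1{2\pi}\int Fe\,dP\,d\theta\,d\tau\ \ge\ \lim\int\fin\,\Xi\,dm=\int\bar\rho\,\Xi\,dm=\frac1{2\pi}\int\bar\rho(R)\,e\,dP\,d\theta\,d\tau .
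\]
The last equality uses $dP\,d\theta=|R'|\,d\vt\,ds$ and $dJ=|R'|\,d\tau$. This proves \eqref{e:out}.

Next take a branch with $S>0$, $S'>0$, and an interval $[\tau_1,\tau_2]$ inside it. Apply Lemma~\ref{l:capt} and \eqref{e:in} on $\Delta=R([\tau_1,\tau_2])$. For $\tau>\tau_2$ in the branch we obtain
\[
\int_{S(\tau_1)}^{S(\tau_2)}F(A,\tau)\,dA\ \ge\ \liminf\frac1\delta\int_{J\in\Delta}\fin\mathbf 1_\Gamma\,dm\ \ge\ (1-3\beta)\int_{\tau_1}^{\tau_2}\bar\rho(R)S'\,d\tau' .
\]
Letting $\beta\to0$ and using the complementary weight gives equality of the outer integrals.

By Lemma~\ref{l:area}, Condition $B$ and Sard's theorem, for a.e.\ $A>0$ all solutions of $S(\tau)=A$ satisfy $R'\ne0$ and $S'\ne0$. Together with \eqref{e:adiab}, this shows that for a.e.\ $A$
\begin{equation}\label{e:well}
F(A,\cdot)=\bar\rho(R(\tau))\quad\text{on each bounded component }(\tau,\hat\tau)\text{ of }\{S>A\}.
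\end{equation}

\subsection{End of the proof}
Multiply the identity $\frac d{d\tau}\int Uf\,dm=\int f\frac{dU}{d\tau}\,dm$ by $\zeta(\delta\tau)$ and integrate in $\tau$. Lemma~\ref{l:corr} and the bound $|\Psi_\nu|\le C\|V_\nu\|_{C^1}/(1+P^2)$ allow us to pass to the limit:
\[
-\iint\zeta'u\rho\,dI\,dT=\lim\frac1\delta\int_0^1\!\!\int_M\bar f\,\frac{dU}{d\tau}\,dm\,d\tau
=\sum_\nu\int_0^1\frac{u'(R)}{2\pi}\iint F\Psi\,dP\,d\theta\,d\tau .
\]
Here $\Psi$ is the limit of $\Psi_\nu$ averaged over the angles at fixed $\theta$. Since $\p_\tau\omega=-gR'$ on the resonant curve,
\[
\Psi=-\frac{\p_\theta V}{1+g^2P^2}-g\,\p_\theta W\,V\,Y'(gP)=R'+X_K\big(P+VY(gP)\big).
\]
The first expression shows that $\iint\Psi\,dP\,d\theta=0$. The second shows that the time average of $\Psi$ over a closed trajectory is $R'$. By \eqref{e:out}, the term of a given resonance equals
\[
\int_0^1(u\circ R)'\Big[\int_0^{S(\tau)}F(A,\tau)\,dA-S\bar\rho(R)\Big]d\tau .
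\]
In the double integral, integrate first in $\tau$. The levels $A<\min S$ contribute zero, by \eqref{e:adiab} and periodicity. By \eqref{e:well}, each component $(\tau,\hat\tau)$ contributes $\bar\rho(R(\tau))(u(R(\hat\tau))-u(R(\tau)))$, and $dA=S'(\tau)\,d\tau$ at its left end. We obtain \eqref{e:kin} integrated against $\zeta$.

Thus every limit $\rho$ solves \eqref{e:kin} for $T\ge T_0$, and by Lemma~\ref{l:uniq} it is determined by $\rho(\cdot,T_0)$. Weights with horizon $0$ give solutions with values in $[0,1]$ for an $L^1$-dense set of initial values in $[0,1]$. Linearity and Lemma~\ref{l:uniq} give the semigroup $\mathcal P_T$, which preserves positivity, integrals and constants. Adding a factor $u_i(I_\e(T_i))$ to a weight multiplies $\rho(\cdot,T_i)$ by $u_i$. Hence \eqref{e:fdd} follows by induction on $n$ for our countable family. It extends to all $\rho_0,u_i$ by density and to all $T_i$ by \eqref{e:mean}.\qed

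\section{Crossing resonant zones: proofs}\label{s:zones}

\subsection{Normal form}
\begin{proof}[Proof of Lemma~\ref{l:nf}]
Let $\mathcal L=\nu\p_\varphi+\Omega\cdot\p_\lambda$. Its non-zero eigenvalues have the form $ik'\cdot\Omega/q$ with $k'\in\mathbb Z^d$. So on functions without resonant harmonics $\mathcal L$ is invertible, with a finite loss of derivatives in the angles only. For such a function $N$, the sum
\[
\sum_{0\le j<8r+10}(\nu-\omega)^j(\mathcal L^{-1}\p_\varphi)^j\mathcal L^{-1}N
\]
solves the homological equation $(\omega\p_\varphi+\Omega\cdot\p_\lambda)\,\cdot=N$ with an error $O(\ell^{8r})=O(\e^2)$ in $C^{10}$. Perform two steps of canonical averaging with such generators, at the orders $\e$ and $\e^2$. This is possible for $r\ge30$ and large $r'$. In the variables $(I,\theta)$ the Hamiltonian becomes
\[
H_0-\nu I+\e(\bar H_1+V)+\e^2V_2(I,\theta,\tau)+O_{C^{10}}(\e^3).
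\]
Expansion at $I=R+\delta P$ gives a).

For b), write $O_j$ for a function bounded by $C|I-R|^j$, where each derivative in $I$ or $\tau$ lowers the exponent by one and derivatives in $\theta$ do not change it. We have $(\omega-\nu)^{-1}=O_{-1}$. A generator $\e O_{-1}$ removes $\e V$. It leaves a term $\e^2O_{-2}$ depending on $I,\theta,\tau$, and a remainder $\e^3O_{-4}$. A second generator $\e^2O_{-3}$ removes the dependence of that term on $\theta$. Both steps are legitimate for large $n$, since they change $I$ by $O(\delta/n)$ and $\theta$ by $O(n^{-2})$. In the new variables $(J,\tilde\theta)$ the Hamiltonian is
\[
(H_0-\nu J+\e\bar H_1)+\e^2N_2(J,\tau)+\e^3N_3,\qquad N_2=O_{-2},\quad N_3=O_{-4}.
\]
Adding the integral in \eqref{e:phase} to $\tilde\theta$ is a canonical change that removes the terms in parentheses. In the variables $p=J/\delta$, $\vt$ and the time $s$, the Hamiltonian is $\e N_2+\e^2N_3$. These two terms are $O(n^{-2})$ and $O(n^{-4})$, and each $p$-derivative at fixed $\tilde\theta$ gains a factor $n^{-1}$. At fixed $\vt$ we have $\p_p\tilde\theta=O(n)$ and $\p_p^2\tilde\theta=O(1)$, because $|\tau-\tau_*(J)|=O(\delta n)$. So the vector field is $O(n^{-3})$ and its derivative is $O(n^{-2})$. Since $(J-R)/\delta$ changes at a rate close to $-R'$, integration gives b).
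\end{proof}

Fix $J_0$, and measure $p=(J-J_0)/\delta$ and $s=(\tau-\tau_*(J_0))/\delta$ from the crossing. For bounded $p$ and $s$, the equations and the generators above converge, with their derivatives, to those of the frozen auxiliary system. Statement b) applies to that system as well. There $\vt=\tilde\theta+g(p-R's)^2/(2R')$, and therefore
\begin{equation}\label{e:frozen}
p=P+R's+O(|s|^{-1}),\qquad K=R'\vt+O(s^{-2}),\qquad \p_\vt K=R'+O(s^{-2}).
\end{equation}

\subsection{Scattering}
\begin{proof}[Proof of Lemma~\ref{l:scat}]
Take a large $s_0$. On $|s|\le s_0$ the flow converges in $C^1$ to the frozen flow. The parts of the window with $|s|\ge s_0$ give maps that are $O(s_0^{-1})$-close to the identity in $C^1$. At a weak crossing every frozen trajectory goes to infinity in both directions. So, again by Lemma~\ref{l:nf}b, the frozen maps from $-s_0$ to $s_0$ converge in $C^1$ as $s_0\to\infty$, and $\mathcal K_{\mathbf a}$ has the same limit. By \eqref{e:frozen} this limit preserves $\vt$ and changes $p$ by $\sigma(\vt)=-\int\p_\theta V\,ds$, the integral being taken along $K=R'\vt$.

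Assume $R'>0$; the other case is symmetric. Let $\theta(\cdot)$ be the inverse of the analytic diffeomorphism $W/R'$. Then
\[
\sigma(\vt)=\sqrt{2R'/g}\int_0^\infty\big(\theta'(\vt-y)-1\big)\,y^{-1/2}\,dy .
\]
The function $\theta'-1$ is periodic, analytic, of zero mean, and not zero. The integral multiplies its $j$-th Fourier coefficient by $\sqrt{\pi/(ij)}$. Hence $\sigma$ is analytic and non-constant, and it depends continuously on the data.

The controls act only in the end pieces of the window. There $n\asymp\ell/\delta$, and the time $s$ spent is $O(n)$. Differentiating the vector field $O(n^{-3})$ in $\mathbf a$ costs at most the factor $\p_{\mathbf a}\tilde\theta=O(B\ell/\delta)$. Thus $\p_{\mathbf a}\mathcal K_{\mathbf a}=O(n^{-2}B\ell/\delta)=O(\ell^{r-1})$.
\end{proof}

\subsection{Capture}
\begin{proof}[Proof of Lemma~\ref{l:capt}]
Each well is bounded by a homoclinic loop of a non-degenerate saddle. Let $h$ be $K$ minus its value at this saddle. By Lemma~\ref{l:nf}a,
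\[
dh/ds=\delta G+O(\e),\qquad G=\p_\tau h+X_{K_1}h,
\]
where $X_{K_1}$ is the Hamiltonian field of $K_1$. The function $G$ vanishes at the saddle. The integral of $X_{K_1}h$ along the loop is zero, and that of $\p_\tau h$ is minus the derivative of the enclosed area. Hence
\[
\oint G\,ds=-\Theta,\qquad\Theta=2\pi S'/q>0.
\]

Start at the moment $\tau^-$ with the circle on which $J$ and $\lambda$ are fixed, parametrized by $\vt$, and follow it until $\tau_*(J)-\delta s_0$. Its image converges in $C^1$, up to an error $O(s_0^{-1})$ in the variables $(p,\vt)$ that itself converges as $\e\to0$, to the circle $p=0$. Denote the limit curve by $\mathcal C$. By \eqref{e:frozen}, along it $\p_\vt K=R'+O(s_0^{-1})$. So for large $s_0$ it crosses transversally the incoming separatrix of each of the $q$ saddles. Let $c$ be the integral of $G$ along the separatrix from the point of crossing to the saddle. Define $\Gamma$ as the set of $\vt$ such that, for one of the saddles,
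\[
\beta\Theta\le h/\delta+c\le(1-\beta)\Theta\quad\text{at the moment }\tau_*(J)-\delta s_0 .
\]
For large $s_0$ this gives the stated bound on $|\Gamma|$. The definition uses $H$ only in the inner window. If for some $H$ it makes no sense, or gives $|\Gamma|<\e$, we set $\Gamma=\mathbb T$. Rational $\beta$ and integer $s_0$ give the countable family. Between the entrance and $\tau^-$ the variables $p,\vt$ change by $O(\e/\ell^2)=o(\delta)$. So trajectories with entrance phase in $\Gamma$ satisfy the displayed inequalities up to $o(1)$.

Near the saddle choose coordinates with $h=x_1x_2$, and consider the square $|x_i|\le r_0$. In it
\[
\frac{dx_1}{ds}=\Upsilon x_1+O(\delta),\qquad \frac{dx_2}{ds}=-\Upsilon x_2+O(\delta),\qquad\frac{dh}{ds}=O\big(\delta(|x_1|+|x_2|)\big),
\]
with a positive function $\Upsilon\asymp1$. As long as $|h|\ge\beta\Theta\delta/4$, we have $|x_i|\ge|h|/r_0\gg\delta$ for small $r_0$. Then $|x_1|$ grows and $|x_2|$ decays exponentially. So a passage through the square that starts with $|h|\ge\beta\Theta\delta/2$ takes time $O(|\ln|h||)$ and changes $h$ by $O(r_0\delta)$. For $r_0$ small in terms of $\beta$, this also justifies the assumed bound on $|h|$. Outside the square the trajectory follows the frozen one, for a bounded time on each piece.

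Consequently our trajectory first reaches the square with $h\ge\beta\Theta\delta/2$. It passes the saddle, goes around the loop, and returns with $h\le-\beta\Theta\delta/2$. Fix a small $h_*>0$. While $h\ge-h_*$, each further revolution takes time $O(|\ln|h||)$ and lowers $h$ by an amount between $\Theta\delta/2$ and $C\delta$. So $h=-h_*$ is reached after a slow time $O(h_*|\ln h_*|)$, with $A=S(\tau_*(J))+O(h_*|\ln h_*|)$. Since $S$ increases, one-frequency averaging applies from then on, and $A$ changes by $O(\delta)$. As $h_*$ is arbitrarily small, the lemma follows.
\end{proof}

\section{Pairs of trajectories}\label{s:pairs}

Consider a crossing as in Lemma~\ref{l:scat}. Take an arc of length less than $1$ on which $|\sigma'-c_0|<|c_0|/10$ for some constant $c_0\ne0$. A closed arc in its interior is called a \emph{gate}. Since $\sigma'$ has finitely many zeros, finitely many disjoint gates cover the circle up to a set of arbitrarily small length.

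Describe a pair of points with the same $\lambda$ by $z=(p,\vt^0,p',\vt'^0)$, where $p,p'$ lie in a fixed bounded range. Given a gate, define an operator $\mathcal Q$ on densities of pairs as follows. Move both points through the window with the same controls, keep the pair only if both entrance phases $\vt,\vt'$ lie in the gate, and average over the controls.

\begin{lemma}\label{l:pairs}
$\mathcal Q=\mathcal Q_1+\mathcal Q_2$, where $\mathcal Q_1,\mathcal Q_2$ are positive operators with
\[
\|\mathcal Q_1\|_{L^1\to L^\infty}\le C,\qquad\|\mathcal Q_2\|_{L^\infty\to L^\infty}\le1,\qquad\|\mathcal Q_2\|_{L^2\to L^2}\le C\e^{1/16}.
\]
\end{lemma}
\begin{proof}
Each point undergoes the shift of phase by $\alpha_-$, the map $\mathcal K_{\mathbf a}$, and the shift by $\alpha_+$. Let $\tilde z$ be the resulting pair and $\tilde p,\tilde p'$ its actions. Put
\[
|z|=\dist(\vt^0,\vt'^0)+B|p-p'|,\qquad D=B^{1/4}.
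\]
We prove two claims for fixed $z$ with $|z|>0$.
\begin{itemize}
\item[(i)] The probability that the pair is kept and $|\tilde z|\le\min(|z|,D)$ is $O(B^{-1/2})$.
\item[(ii)] If $|z|>D$, then on the event that the pair is kept and $|\tilde z|>D$, the law of $\tilde z$ has density $O(1)$.
\end{itemize}

\emph{Close pairs.} Let $|z|\le D$ and $\varrho=\min(|z|,1)$. By \eqref{e:alpha}, $\vt-\vt'=\vt^0-\vt'^0+Bb_-(p-p')$. If $B|p-p'|\le\varrho/4$, then $\dist(\vt,\vt')\ge\varrho/2$. Otherwise $\vt-\vt'$ is uniform on an interval of length at least $\varrho/2$. In both cases $\dist(\vt,\vt')\ge B^{-1/2}\varrho$ except with probability $O(B^{-1/2})$. For such a pair in the gate, Lemma~\ref{l:scat} gives
\[
|\tilde z|\ge B|\tilde p-\tilde p'|\ge\tfrac12|c_0|B^{1/2}\varrho-2|z|\ge\big(\tfrac12|c_0|B^{1/4}-2\big)|z|>|z|.
\]
This proves (i) in this case.

\emph{Distant pairs.} Let $|z|>D$. Replace $(a_-,b_-)$ by the values $\alpha,\alpha'$ of $\alpha_-$ at the two points. By \eqref{e:alpha}, the inverse of this linear change has norm $O(1/D)$. So $(\alpha,\alpha')$ is uniform on a parallelogram containing a disc of radius $\gtrsim D$. Moreover, the explicit dependence of $\mathcal K_{\mathbf a}$ on $\mathbf a$ contributes only $O(1/D)$ to derivatives in $\alpha,\alpha'$.

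The pair is kept on a union of convex pieces of the parallelogram, one for each pair of lifts of the gate. The number of pieces is at most a constant times the area. For fixed $a_+,b_+$, the map $(\alpha,\alpha')\mapsto(\tilde p,\tilde p')$ has derivative $\operatorname{diag}(\sigma'(\vt),\sigma'(\vt'))+o(1)$. It is therefore injective on each piece, with Jacobian bounded below. So $(\tilde p,\tilde p')$ has bounded density on a bounded set, and $B|\tilde p-\tilde p'|\le D$ has probability $O(D/B)$. This completes (i).

For (ii), fix a target $z_1$ with $|z_1|>D$. Replace also $(a_+,b_+)$ by the values $\alpha_1,\alpha_1'$ of $\alpha_+$ at the two actions of $z_1$. The equation $\tilde z=z_1$ is equivalent to
\[
\big(\mathcal K_{\mathbf a}(p,\vt^0+\alpha)+(0,\alpha_1),\ \mathcal K_{\mathbf a}(p',\vt'^0+\alpha')+(0,\alpha_1')\big)=z_1 .
\]
At a solution, the left-hand side has the same Jacobian as $\tilde z$, because the two maps differ by a shear. Up to $o(1)$, its derivative in $(\alpha,\alpha_1,\alpha',\alpha_1')$ consists of two blocks $\left(\begin{smallmatrix}\sigma'&0\\1&1\end{smallmatrix}\right)$. Cut the range of $(\alpha_1,\alpha_1')$ into unit squares. The product of a piece and a square contains at most one solution, and the Jacobian there is bounded below. The number of such products is at most a constant times the volume of the range of the four parameters. The change of variables formula gives (ii).

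\emph{Decomposition.} Let $\mathcal Q_1$ correspond to the event $|z|,|\tilde z|>D$; it is bounded by (ii). The remaining transitions satisfy $|\tilde z|\le\min(|z|,D)$ or $|z|\le\min(|\tilde z|,D)$. Split $\mathcal Q_2=\mathcal Q'+\mathcal Q''$ accordingly. All maps preserve volume, so each of these operators has norm at most $1$ in $L^1$ and in $L^\infty$. By (i), $\|\mathcal Q'\|_{L^1\to L^1}=O(B^{-1/2})$.

The inverse passage has the same form, with $-\sigma$ in place of $\sigma$. For a kept pair, the phases entering $\mathcal K_{\mathbf a}^{-1}$ lie in a slightly larger gate. So (i) for the inverse passage gives $\|\mathcal Q''\|_{L^\infty\to L^\infty}=O(B^{-1/2})$. By the Riesz--Thorin theorem, both operators have norm $O(B^{-1/4})=O(\e^{1/16})$ in $L^2$.
\end{proof}

\section{Distribution of phases: proof}\label{s:phases}

In this section we prove Theorem~\ref{t:phases}. We consider only $\e$ in the set
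\[
\mathcal N=\{\e:\ \dist(j\Omega_1/\e,2\pi\mathbb Z)\ge\e\ \text{ for }1\le j\le\e^{-3/4}\}.
\]
Its complement has relative measure $O(\e_0^{1/4})$ in $[\e_0/2,\e_0]$, so $\mathcal N$ has density one. Call random variables $Y_\e$ \emph{negligible} if $\mathsf E|Y_\e|=O(\e^c)$ on $\mathcal N$ for some $c>0$. Then almost surely $|Y_\e|/\e$ is integrable on $\mathcal N$ near $0$. Hence $Y_\e\to0$ along a set of density one.

\subsection{Localization}
Put $L=6r'+16$ and $N=16(L+2)$, and fix $\beta>0$. Consider a Hamiltonian for which the given interval is a branch. Take an action $I^*$ in the interior of the domain of $\tau_*$ that has the property in Condition $A$. Near the accumulation point, different moments of crossing belong to different resonances, and $\|V_\nu\|_{C^1}\to0$ along them. So $I^*$ has infinitely many weak crossings with $V\not\equiv0$ in each period. Choose $N$ of them, at moments $\tau_1,\dots,\tau_N$, and a moment $\tau_0$, so that
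\[
\tau_*(I^*)-1<\tau_0<\tau_1<\dots<\tau_N<\tau_*(I^*).
\]
For each of these crossings choose finitely many disjoint gates of total normalized length at least $1-\beta/N$.

These choices remain valid for nearby Hamiltonians and actions. Let $\mathcal U\times\Delta^*\subset\mathcal X\times(0,1)$ be a strictly smaller neighborhood. We will prove that for every interval $\Delta\subset\Delta^*$ and every $\Lambda\ge1$ there are negligible $Y_\e$ such that
\begin{equation}\label{e:local}
Z_\e(\Delta)\ge-\beta|\Delta|-C/\Lambda-|Y_\e|-o(1)\qquad\text{if }(H_0,H_2)\in\mathcal U,
\end{equation}
with $C$ independent of $\Lambda$.

This implies the theorem. Indeed, $\mathcal X$ is separable, so for each rational $\beta$ countably many sets $\mathcal U\times\Delta^*$ cover all the pairs (Hamiltonian, action) considered above. We use \eqref{e:local} only for rational $\Delta$ and integer $\Lambda$. Almost surely, all the corresponding $Y_\e$ tend to zero along one set of density one. By Condition $A$, an arbitrary $\Delta$ is, up to measure $\beta$, a finite disjoint union of intervals to which \eqref{e:local} applies. Since $\psi-1\ge-1$, letting $\Lambda\to\infty$ gives $\liminf Z_\e(\Delta)\ge-2\beta$. The complementary weight gives $\limsup Z_\e(\Delta)\le2\beta$, because $\psi-1$ has zero mean in $\vt$.

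Below we average only over coefficients of scale $\ell$ in $h_0$ and of scale $\eta$ in $h_2$. They change the Hamiltonian by $o(1)$ in $\mathcal X$. So, when estimating expectations on the event $(H_0,H_2)\in\mathcal U$, we may assume that our choices are valid for all values of these coefficients.

\subsection{Good trajectories}
Start at the moment $\tau_0$ from $x=(I,\varphi,\lambda)$ with $I\in\Delta$. Consider the windows of the cell of $I$ for the $N$ chosen crossings and for the given branch. Call $x$ \emph{good} if
\begin{itemize}
\item $I$ is at least $3\Lambda\delta$ away from the ends of its cell and of $\Delta$;
\item $|I(\tau)-I|\le\Lambda\delta$ until the entrance to the last window;
\item in each of the first $N$ windows the entrance phase lies in a gate.
\end{itemize}
The first two requirements remove measure $o(1)+C/\Lambda$, by \eqref{e:mean}. The flow and the change to $(J,\vt)$ preserve area, so the third removes at most $\beta|\Delta|$. Thus the entrance data of good trajectories in the last window fill $\{J\in\Delta\}$ up to measure $\beta|\Delta|+C/\Lambda+o(1)$.

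Good points are divided into finitely many types according to their sequence of gates. For a given type, let $\Phi(x)$ be the value of $\psi-1$ at the entrance to the last window if $x$ is good and of this type, and let $\Phi(x)=0$ otherwise. For every $\lambda$,
\begin{equation}\label{e:Phi}
\int|\Phi|\,dI\,\frac{d\varphi}{2\pi}\le2 .
\end{equation}
On the remaining entrance data we use $\psi-1\ge-1$. Since $\bar f$ changes by $O(\delta)$ along trajectories, \eqref{e:local} will follow if, for each type,
\begin{equation}\label{e:goal}
\int\bar f(x,\tau_0)\Phi(x)\,dm\quad\text{is negligible.}
\end{equation}

\subsection{Separation from the past}
Given $\lambda$, take the term of $h_2$ of scale $\eta$ whose center is nearest to $(\lambda_1+\e\Omega_1,\tau_0+\e^2)$. Let $\xi(\lambda)\in[-1,1]^4$ be its coefficients, and let $\overline\Phi(x)$ be the average of $\Phi(x)$ over $\xi(\lambda)$.

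Fix the initial value of $\lambda$, let $\lambda^{(j)}$ be its value at the moment $\tau_0+j$, and put $\xi^{(j)}=\xi(\lambda^{(j)})$. Only $j=O(1/\delta)$ matter. At the moments $\tau_0+\e^2+j'+O(\eta)$ we have
\[
\lambda_1=\lambda_1^{(j)}+\e\Omega_1+(j'-j)\Omega_1/\e+O(\e^2).
\]
Since $\e\in\mathcal N$, the term with coefficients $\xi^{(j)}$ acts on these trajectories only during $(\tau_0+j,\tau_0+j+2\e^2)$. In particular, the $\xi^{(j)}$ belong to different terms and are independent.

Freeze all other coefficients. If $\zeta(\delta(\tau_0+j))\ne0$, the horizon of the weight has passed, so $f(I,\varphi,\lambda^{(j)},\tau_0+j)$ depends only on the $\xi^{(j')}$ with $j'<j$. The function $(\Phi-\overline\Phi)(I,\varphi,\lambda^{(j)})$ depends only on $\xi^{(j)}$ and has zero mean. The integrals of their product over $I,\varphi$ are therefore martingale differences, bounded because of \eqref{e:Phi}. Summing with the factors $\delta\zeta(\delta(\tau_0+j))$ and integrating over the initial $\lambda$, we get
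\[
\mathsf E\Big|\int\bar f(x,\tau_0)(\Phi-\overline\Phi)\,dm\Big|^2=O(\delta).
\]
As $\bar f$ is bounded, \eqref{e:goal} is reduced to the estimate
\begin{equation}\label{e:second}
\mathsf E\,\overline\Phi(x)^2=O(\e^{1/5}),\quad\text{uniformly in }x .
\end{equation}
This estimate involves only one period of the motion.

\subsection{End of the proof}
Fix $x$ and put $p=(J-I(x))/\delta$. Freeze all coefficients except $\xi(\lambda)$, the controls of the first $N$ windows, and $a_-,b_-$ of the last window. The windows do not move when these coefficients change, so the coefficients remain independent and uniform. The test $\psi$ depends on none of them. The square $\overline\Phi(x)^2$ is the average of the product of the values of $\Phi$ for two trajectories starting at $x$, with independent copies of $\xi(\lambda)$ and the same controls.

Until the moment $\tau_0+2\e^2$, that is, during a time $t=2\e$, the point moves by $O(\e)$ and the linearized flow is $\mathrm{id}+O(\e)$. The chosen term of $h_2$ acts for a time $t\asymp\eta$. So the derivative of the endpoint $(I,\varphi)$ in $\xi$ is a scalar $\asymp\e^2\eta^{r'+2}$ times a matrix. Up to $o(1)$, its columns are the Hamiltonian fields of $\kappa$, $\kappa I$, $\kappa\cos\varphi$, $\kappa\sin\varphi$ at $x$. Two of them are uniformly independent for $I\in\Delta^*$. Fixing the other two components of $\xi$, we see that the endpoint has density $O((\e^2\eta^{r'+2})^{-2})=O(\e^{-L})$. Hence the density of the pair, with actions measured in units of $\delta$, has $L^2$ norm $O(\e^{-L})$.

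Between the windows both points are moved by one area-preserving map, which does not depend on the remaining random coefficients. This changes neither $L^2$ nor $L^\infty$ norms. In each of the first $N$ windows we apply Lemma~\ref{l:pairs}. Restricting to good trajectories only decreases the density, and keeps $|p|,|p'|\le2\Lambda$ at the ends of the windows. By induction, at the entrance to the last window the pairs of the given type have, in the variables $(p,\vt^0,p',\vt'^0)$, a density at most
\begin{equation}\label{e:dens}
C+\varpi,\qquad\|\varpi\|_{L^2}=O(\e^{N/16-L})=O(\e^2),
\end{equation}
supported in a bounded set. This density does not depend on the last $a_-,b_-$.

It remains to average over these two coefficients. Let $\alpha,\alpha'$ be the shifts \eqref{e:alpha} of the two phases. The difference $\alpha-\alpha'$ is uniform on an interval of length $2B|p-p'|$. Given this difference, $\alpha$ is uniform on a longer interval, of length $2B\ell/\delta$. So the law of $(\alpha,\alpha')$ on $\mathbb T^2$ has density $1+O(1/(B|p-p'|))$ with respect to the normalized measure, and its marginals have bounded densities. The function $\psi-1$ has zero mean in $\vt$, has $L^1$ norm at most $2$, and is bounded by $1/\e$. Hence the average of the product of its two values is
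\[
O\Big(\min\Big(\frac1\e,\ \frac1{B|p-p'|}\Big)\Big).
\]
Integrating against \eqref{e:dens} gives $O(B^{-1}|\ln\e|+\e)$. This proves \eqref{e:second} and Theorem~\ref{t:phases}.\qed

\appendix
\section{Areas of the wells}

\begin{proof}[Proof of Lemma~\ref{l:area}]
Only resonances in the bounded range of $\omega$ matter, and for them $R_\nu$ is uniformly bounded in $C^5$. Let $e=\|V_\nu\|_{C^2}$; we may assume $e>0$. Put
\[
E_\pm(\theta,\tau)=\max_{0\le y\le2\pi}\big(W(\theta\pm y,\tau)-W(\theta,\tau)\big),\qquad E=\min(E_+,E_-).
\]
Then $S=\pi^{-1}\int_0^{2\pi}\sqrt{2E/g}\,d\theta$, and $E=0$ where $|R'|\ge e$.

Cut the period of $\tau$ into $O(e^{-1/4})$ pieces of length at most $e^{1/4}$. On each piece $R'$ differs from its cubic Taylor polynomial by $O(e)$, and their second derivatives differ by $O(e^{1/2})$. So within a piece the set $\{|R'|\le e\}$ is covered by at most three intervals on which $R'=O(e)$. On such an interval, of length $l$, Markov's inequality for polynomials gives $R'''=O(e/l^2)$. Therefore $0\le E_\pm\le Ce$ there, and $\p_\tau^2E_\pm\ge-Ce/l^2$ in the sense of distributions.

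If $u\ge0$ and $u''\ge-2c^2$ on an interval of length $l$, then $\Var\sqrt u\le cl+2\max\sqrt u$. To see this, approximate $u$ by smooth functions with finitely many critical points. On an interval of monotonicity of length $l'$ adjacent to an interior maximum, $u$ falls by at most $c^2l'^2$, so $\sqrt u$ falls by at most $cl'$. There are at most two other intervals of monotonicity.

It follows that $\sqrt E$ has variation $O(\sqrt e)$ on each of our intervals, and $O(e^{1/4})$ in total. It is continuous, of bounded variation, and locally Lipschitz where it is positive. Hence it is absolutely continuous in $\tau$. By Fubini's theorem so is $S$, and $\max S+\Var S=O(e^{1/4})$. Finally, $e$ decays faster than any power of $q+|k|$.
\end{proof}

\section{Kinetic equation: proofs}

\begin{proof}[Proof of Lemma~\ref{l:uniq}]
Let $\gamma_\pm(I)\,dI$ be the sum over $\nu$ of the images of the measures $(S')_\pm d\tau$ under $R$. By Lemma~\ref{l:area} and Condition $B$, $\gamma_\pm\in L^1$. Extend all functions of $I$ by zero to $\mathbb R$. For smooth $u$,
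\[
\int vu'\,dI=-\sum_\nu\int S\,(u\circ R)'\,d\tau=\sum_\nu\int S'\,u(R)\,d\tau .
\]
So $v\in W^{1,1}(\mathbb R)$ and $v'=\gamma_--\gamma_+$.

Let $\mathcal G\rho\,dI$ be the sum of the images of $\rho(R)(S')_+d\tau$ under the maps $\tau\mapsto R(\hat\tau)$. The map $\tau\mapsto\hat\tau$ takes $(S')_+d\tau$ to $(S')_-d\tau$. Thus $\mathcal G1=\gamma_-$. Also $\int|\mathcal G\rho|\le\int\gamma_+|\rho|$. Equation \eqref{e:kin} reads
\[
\p_T\rho+\p_I(v\rho)=\mathcal G\rho-\gamma_+\rho .
\]

We use the renormalization theorem of DiPerna and Lions \cite[\S II.1]{DL}. It states that if $v\in W^{1,1}$, $\rho$ is bounded, and $\p_T\rho+\p_I(v\rho)=G$ is locally integrable, then for every $\phi\in C^1$
\begin{equation}\label{e:renorm}
\p_T\phi(\rho)+\p_I(v\phi(\rho))=\phi'(\rho)G+(\phi(\rho)-\rho\phi'(\rho))\,v',
\end{equation}
with initial value $\phi(\rho(\cdot,0))$. Take $\phi(\rho)=\sqrt{\rho^2+c^2}-c$, integrate in $I$, and let $c\to0$. We obtain
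\[
\frac d{dT}\int|\rho|\,dI\le\int(|\mathcal G\rho|-\gamma_+|\rho|)\,dI\le0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:relax}]
By density it suffices to consider bounded initial values. The operators $\mathcal P_T$ are contractions in $L^1$ and $L^\infty$, hence in $L^2$, and they are weakly continuous in $T$. By the mean ergodic theorem, the averages converge to a bounded stationary solution $\rho$. Integrating \eqref{e:renorm} with $\phi=\rho^2$ gives
\[
0=\int\big((\gamma_++\gamma_-)\rho^2-2\rho\,\mathcal G\rho\big)\,dI=\sum_\nu\int_0^1(S')_+\big(\rho(R(\hat\tau))-\rho(R(\tau))\big)^2d\tau .
\]
Hence $\mathcal G\rho=\gamma_-\rho$, and the stationary equation becomes $(v\rho)'=v'\rho$. On an interval where $v\ne0$, the function $\rho=(v\rho)/v$ is locally absolutely continuous and has zero derivative.
\end{proof}

\begin{thebibliography}{99}
\bibitem{N14} A. I. Neishtadt, Averaging, passage through resonances, and capture into resonance in two-frequency systems, \emph{Russian Math. Surveys} 69 (2014), 771--843.
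\bibitem{N76} A. I. Neishtadt, Averaging in multifrequency systems II, \emph{Soviet Phys. Dokl.} 21 (1976), 80--82.
\bibitem{AKN} V. I. Arnold, V. V. Kozlov, A. I. Neishtadt, \emph{Mathematical Aspects of Classical and Celestial Mechanics}, 3rd ed., Springer, 2006.
\bibitem{NO} A. Neishtadt, A. Okunev, Averaging and passage through resonances in two-frequency systems near separatrices, arXiv:2108.08540.
\bibitem{ANVM1} A. V. Artemyev, A. I. Neishtadt, A. A. Vasiliev, D. Mourenas, Kinetic equation for nonlinear resonant wave-particle interaction, \emph{Phys. Plasmas} 23 (2016), 090701.
\bibitem{ANVM2} A. V. Artemyev, A. I. Neishtadt, A. A. Vasiliev, D. Mourenas, Kinetic equation for systems with resonant captures and scatterings, arXiv:1710.04489.
\bibitem{V} D. Vainchtein et al., Evolution of electron distribution driven by nonlinear resonances with intense field-aligned chorus waves, arXiv:1806.00066.
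\bibitem{D} D. Dolgopyat, Repulsion from resonances, \emph{M\'em. Soc. Math. France} 128 (2012).
\bibitem{BDZ} A. Blumenthal, J. De Simoi, K. Zhang, Diffusion limit for a slow-fast standard map, arXiv:1806.06398.
\bibitem{HSY} B. R. Hunt, T. Sauer, J. A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992), 217--238.
\bibitem{ANV} A. V. Artemyev, A. I. Neishtadt, A. A. Vasiliev, Kinetic equation for nonlinear wave-particle interaction: solution properties and asymptotic dynamics, arXiv:1809.03743.
\bibitem{Kas} T. Kasuga, On the adiabatic theorem for the Hamiltonian system of differential equations in the classical mechanics I--III, \emph{Proc. Japan Acad.} 37 (1961).
\bibitem{BF} M. Brin, M. Freidlin, On stochastic behavior of perturbed Hamiltonian systems, \emph{Ergodic Theory Dynam. Systems} 20 (2000), 55--76.
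\bibitem{BXY} A. Blumenthal, J. Xue, L.-S. Young, Lyapunov exponents for random perturbations of some area-preserving maps including the standard map, \emph{Ann. of Math.} 185 (2017), 285--310.
\bibitem{KP} H. Kesten, G. C. Papanicolaou, A limit theorem for stochastic acceleration, \emph{Comm. Math. Phys.} 78 (1980), 19--63.
\bibitem{DKK} D. Dolgopyat, V. Kaloshin, L. Koralov, Sample path properties of the stochastic flows, \emph{Ann. Probab.} 32 (2004), 1--27.
\bibitem{N17} A. Neishtadt, Averaging method for systems with separatrix crossing, \emph{Nonlinearity} 30 (2017), 2871--2917.
\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989), 511--547.
\end{thebibliography}

\end{document}
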